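# The Skorohod equation outside convex obstacles and in Lipschitz domains with edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tanaka proved that the Skorohod equation for reflecting Brownian motion has a unique strong solution inside any convex domain. We prove the corresponding statement outside any closed convex set with nonempty interior, in any dimension and from any starting point off the set. More generally, we show that reflecting Brownian motion is a strong solution in every Lipschitz domain whose unit normal belongs to the Nikolskii space $B^{1/2}_{2,\infty}$ (Theorem 1.2). This includes all normals of bounded variation, and there is no restriction on the Lipschitz constant. Under a stronger condition, satisfied by graphs of differences of convex functions, uniqueness holds among all solutions, even when a whole cone of directions of reflection is allowed at singular points (Theorem 1.3). As an application we obtain strong existence and pathwise uniqueness for finitely many Brownian hard convex bodies of arbitrary shapes, moving by translation (Theorem 1.7). The proofs rest on an equicontinuity property of additive functionals with uniformly bounded Revuz mass and on a construction of approximately harmonic coordinates.

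## 1. Introduction

Tanaka [17] constructed normally reflecting Brownian motion in an arbitrary convex domain as the unique strong solution of the Skorohod equation. Lions and Sznitman [13] and Saisho [15] replaced convexity by a uniform exterior sphere condition, together with a nondegeneracy condition on the normals. In these works two solutions with the same noise are compared by Gronwall's lemma. The exterior spheres are essential, as they bound the rate at which the boundary can push the solutions apart.

In a general Lipschitz domain, reflecting Brownian motion can be constructed from its Dirichlet form, and it is a weak solution of the same equation [4, 8]. Whether it is determined by its driving noise is known in few cases. Bass, Burdzy and Chen [3] proved pathwise uniqueness in planar domains with Lipschitz constant less than one, under regularity conditions on the local time, and gave counterexamples in certain three-dimensional Lipschitz domains. A shorter proof of the planar theorem is in [1]. For $d\ge3$, Bass and Burdzy [2] proved pathwise uniqueness in $C^{1,\gamma}$ domains with $\gamma>1/2$. They also located a gap in the earlier claim [5] for all $\gamma>0$, and gave evidence that the exponent $1/2$ cannot be lowered.

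None of these results covers Brownian motion reflected off a general convex obstacle. The exterior of a convex set has no exterior spheres along an edge, the normal jumps there, and the edges may be dense in the boundary. To our knowledge, strong existence and pathwise uniqueness have been open in this case. We prove both, as consequences of theorems that require only an averaged form of regularity of the normal.

Let $d\ge2$ and $m=d-1$, and write $x=(x',x_d)\in\mathbb R^m\times\mathbb R$. An open set $D\subset\mathbb R^d$, not necessarily bounded or connected, is called a *Lipschitz domain* if every $z\in\partial D$ has a *chart*. A chart consists of an open ball $U\ni z$, orthonormal coordinates, and a compactly supported Lipschitz function $f$ on $\mathbb R^m$ such that
$$D\cap U=\{x\in U:x_d>f(x')\}.$$
We denote surface measure by $\sigma$ and the inward unit normal, defined $\sigma$-a.e., by $n$. For each $z\in\partial D$ let $\Gamma(z)\subset\mathbb R^d$ be a cone, with $n(z)\in\Gamma(z)$ for $\sigma$-a.e. $z$.

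**Definition 1.1.** Let $x\in D$ and let $W$ be a $d$-dimensional Wiener process with respect to a filtration satisfying the usual conditions. A *solution for $(D,\Gamma)$* from $x$, driven by $W$, is a continuous adapted $\overline D$-valued process $X$ such that
$$X_t=x+W_t+\int_0^t\gamma_s\,dL_s. \tag{1.1}$$
Here $L$ is continuous, adapted and nondecreasing, $\gamma$ is progressively measurable, and for $dL$-a.e. $s$ we have $X_s\in\partial D$, $\gamma_s\in\Gamma(X_s)$ and $|\gamma_s|=1$. The solution is *strong* if it is adapted to the augmented filtration of $W$. It is a *reflecting Brownian motion driven by $W$* if $(X,W)$ has the law of the pair obtained from the Dirichlet form; see Section 3.2.

We use two conditions on the boundary.

### Variation of the normal

We say that $D$ satisfies **(N)** if every boundary point has a chart in which
$$\int_{\mathbb R^m}|\nabla f(y+h)-\nabla f(y)|^2\,dy\le C|h|,\qquad h\in\mathbb R^m. \tag{1.2}$$

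### Variation of the cones of reflection

We say that $(D,\Gamma)$ satisfies **(V)** if every boundary point has a chart with the following property. There are uniformly bounded sets $G(y)\subset\mathbb R^m$ such that $\nabla f(y)\in G(y)$ for a.e. $y$,
$$\Gamma(z)\subset\{\lambda(-p,1):\lambda\ge0,\ p\in G(z')\},\qquad z\in\partial D\cap U,$$
and
$$\int_{\mathbb R^m}\operatorname{diam}G(B_r(y))\,dy\le Cr,\qquad 0<r\le1. \tag{1.3}$$
Here $B_r(y)$ is the open ball and $G(B)=\bigcup_{y\in B}G(y)$. Since $\nabla f$ is bounded and compactly supported, (V) implies (N).

**Theorem 1.2.** *Let $D$ be a Lipschitz domain satisfying* (N), *let $x\in D$, and let $W$ be a Wiener process. Up to indistinguishability there is exactly one reflecting Brownian motion from $x$ driven by $W$, and it is strong.*

**Theorem 1.3.** *Assume that $(D,\Gamma)$ satisfies* (V) *and let $x\in D$. Then every solution for $(D,\Gamma)$ from $x$ is indistinguishable from the process in Theorem 1.2. Thus strong existence and pathwise uniqueness hold for* (1.1).

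**Remark 1.4.** Condition (N) holds if $\nabla f$ has bounded variation. Condition (V) holds, with $\Gamma$ the inward Clarke normal cone, if $f$ is locally a difference of convex functions; see the Appendix. When the boundary is smooth outside a closed polar set, as for a polyhedron, uniqueness already follows by localization. That argument is not available for, say, $f(y)=-\sum_i2^{-i}|y_1-q_i|$, where $(q_i)$ is dense in an interval.

**Remark 1.5.** A normal which jumps across an edge is not in $H^{1/2}$, and for such a normal the two sides of (1.2) are of the same order. Condition (N) also allows $\nabla f$ to be a sum of bounded functions from $BV$, $H^{1/2}$ and $C^{1/2}$. If $|h|$ were replaced by $|h|^\theta$ with $\theta<1$, the condition would admit the $C^{1,\gamma}$ domains with $\gamma=\theta/2<1/2$, the range in which Bass and Burdzy expect their theorem to fail.

**Remark 1.6.** Theorem 1.2 asserts uniqueness only among reflecting Brownian motions, whereas Theorem 1.3 makes no assumption on the law of the solution. We do not treat starting points on $\partial D$.

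We next state the application to convex obstacles. For a closed convex set $K$ and $z\in K$, let $N_K(z)$ be the cone of outer normals at $z$.

**Theorem 1.7.** *Let $K_1,\dots,K_J\subset\mathbb R^d$ be closed convex sets and let $D=\mathbb R^d\setminus\bigcup_iK_i$. Assume that, for each $z\in\partial D$, the sets $K_i$ which contain $z$ have a common interior point. Put*
$$\Gamma(z)=\sum_{i:\,z\in K_i}N_{K_i}(z).$$
*Then strong existence and pathwise uniqueness hold for* (1.1) *from every $x\in D$.*

The case $J=1$ is the exterior of any closed convex set with nonempty interior. For hard bodies, let $C_1,\dots,C_M\subset\mathbb R^l$ be compact convex sets with the origin in their interiors. The translates $x_i+C_i$ and $x_j+C_j$ meet exactly when $(x_1,\dots,x_M)$ lies in the convex set $K_{ij}=\{x_i-x_j\in C_j-C_i\}$. All these sets have the origin as an interior point. Theorem 1.7 therefore gives a unique strong solution for bodies which perform independent Brownian translations and push each other along common normals at contact. For balls this is due to Saisho and Tanaka [16].

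Section 2 outlines the arguments and Section 3 collects preliminaries. Section 4 contains the probabilistic estimates and Section 5 the deterministic construction. The theorems are proved in Section 6. The Appendix verifies (1.3) for differences of convex functions.

## 2. An outline of the proofs

Suppose that two solutions separate at a random time $\tau$. Their distance must then cross every small dyadic scale, and the crossings accumulate at $\tau$. We show that each crossing requires a fixed amount of activity, and that there is too little activity just after $\tau$.

### Estimates near a random time

Activity is measured by additive functionals and by the oscillations of functions along the path. The geometry gives only $L^1$ bounds, of order $N$ for $N$ scales. On their own, such bounds allow separation to occur at a finite rate. Lemmas 4.1 and 4.2 improve $O(N)$ to $o(N)$ on time intervals shrinking to any given random time, and they require no uniform integrability. This is what allows curvature measures with singular parts. Counting scales in this way is related to the logarithmic estimates of Bass and Burdzy [2], Crippa and De Lellis [10], and Champagnat and Jabin [7]. The two lemmas use the classical truncation of potentials and the decomposition of Lyons and Zheng [14].

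### Approximately harmonic coordinates

Condition (N) is quadratic, so the terms which are linear in the oscillation of the normal must be removed. Bass and Burdzy remove them with harmonic coordinates, in the spirit of Zvonkin [18]. Near a reentrant edge such coordinates are not Lipschitz. We instead correct one frequency at a time, with coefficients depending on the lower frequencies as in Bony's paraproducts [6]. At each point we retain only a set of frequencies whose total amplitude is small. The omitted terms turn out to be quadratic as well. The coordinates must be changed from time to time along the path, and Lemma 4.2 bounds the number of changes.

## 3. Preliminaries

### 3.1. Notation

We write $\langle x\rangle=(1+|x|^2)^{1/2}$. The gradient in $x'$ is $\nabla'$, and $\nabla^a$ denotes the derivatives of order $a$. In a chart we put $\hat y=(y,f(y))$. Constants $C_0$ depend only on $d$, $f$ and the order of the derivatives involved. Constants $C$ may also depend on other fixed data, including the parameter $\varepsilon$ of Section 5. They never depend on $j,k,N$ or on the parameters $c$ and $\eta$ introduced below. Both kinds of constants may change from line to line.

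### 3.2. Reflecting Brownian motion and its Dirichlet form

The form $\mathcal E(u,\varphi)=\frac12\int_D\nabla u\cdot\nabla\varphi$ on $H^1(D)$ is a regular Dirichlet form on $\overline D$. Put $\mathcal E_1(u,\varphi)=\mathcal E(u,\varphi)+\int_Du\varphi$. The associated diffusion $X$ is conservative. It is Brownian motion until it reaches $\partial D$, and its law $P_x$ is well defined for every $x\in D$. Let $P_D=\int_DP_x\,dx$. We always use quasi-continuous Borel versions of functions in $H^1(D)$.

We need the following standard facts; see [11, Chapter 5] and [4, 8, 14].

**(F1)** We have $X_t=X_0+W_t+\int_0^tn(X_s)\,dL_s$, where $W$ is a Wiener process and $L$ is the continuous additive functional with Revuz measure $\sigma/2$. In particular, $dL$ does not charge the times at which $X$ lies in a given $\sigma$-null set. This is the pair $(X,W)$ in Definition 1.1.

**(F2)** The measure $P_D$ is invariant under time reversal on $[0,T]$. For $u\in H^1(D)$ let $M^u_t=\int_0^t\nabla u(X_s)\cdot dW_s$, and let $\widehat M^u$ be the same functional of the reversed path. Then, $P_D$-a.e., $u(X_t)$ is continuous and
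$$u(X_t)-u(X_0)=\tfrac12M^u_t-\tfrac12\big(\widehat M^u_T-\widehat M^u_{T-t}\big),\qquad t\le T. \tag{3.1}$$

**(F3)** Let $a$ on $D$ and $b$ on $\partial D$ be nonnegative bounded Borel functions with bounded supports. Put $\mu=a\,dx+\frac12b\,d\sigma$ and
$$A_t[a,b]=\int_0^ta(X_s)\,ds+\int_0^tb(X_s)\,dL_s .$$
The *potential* of $\mu$ is the function $u\ge0$ in $H^1(D)$ such that $\mathcal E_1(u,\varphi)=\int\varphi\,d\mu$ for all $\varphi\in H^1(D)$. It satisfies $A_t[a,b]=S_t[u]$, $P_D$-a.e., where
$$S_t[u]=u(X_0)-u(X_t)+M^u_t+\int_0^tu(X_s)\,ds .$$

The process $S[u]$ is defined and continuous for every $u\in H^1(D)$, and it is linear in $u$. By (3.1) and Doob's inequality,
$$E_D\sup_{t\le T}\big(u(X_t)^2+S_t[u]^2\big)\le C_T\,\mathcal E_1(u,u). \tag{3.2}$$

### 3.3. Extension of boundary weights

Given a chart and a bounded measurable function $\beta\ge0$ on $\mathbb R^m$, define
$$\mathcal T_j\beta(x)=\int_{\mathbb R^m}2^{jm}\langle2^j(x-\hat y)\rangle^{-m-2}\beta(y)\,dy,\qquad x\in\mathbb R^d.$$
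This function is smooth and is bounded by $C_0\|\beta\|_\infty$. The corresponding inequalities for the kernel give
$$|\nabla^a\mathcal T_j\beta|\le C_02^{aj}\mathcal T_j\beta,\qquad \mathcal T_j\beta(x)\le C_0\langle2^j(x-z)\rangle^{m+2}\mathcal T_j\beta(z). \tag{3.3}$$
The distance $|x-\hat y|$ is comparable to $|x'-y|+|x_d-f(x')|$. Hence Young's inequality gives, for $p=1,2$,
$$\|\mathcal T_j\beta(\hat y+te_d)\|_{L^p(dy)}\le C_0\langle2^jt\rangle^{-2}\|\beta\|_p . \tag{3.4}$$

## 4. Estimates near a random time

In this section $X$ is a reflecting Brownian motion in an arbitrary Lipschitz domain. It is defined on any probability space, and $X_0$ has a bounded density. Its law is therefore at most $CP_D$. We fix $T>0$ and random variables $0\le\tau\le t_N\le T$ such that $t_N\to\tau$ a.s. They need not be stopping times or functions of $X$.

**Lemma 4.1.** *Let $a_N,b_N$ be as in* (F3), *with $\sup_N\big(\int a_N\,dx+\int b_N\,d\sigma\big)<\infty$. Then*
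$$A_{t_N}[a_N,b_N]-A_\tau[a_N,b_N]\to0\quad\text{in probability.}$$

**Lemma 4.2.** *Let $\varepsilon>0$, and let $u_N\in C_c^\infty(\mathbb R^d)$ satisfy $\int_D|\nabla u_N|^2\le CN$. Let $J_N$ be the largest number of nonoverlapping subintervals of $[\tau,t_N]$ on each of which $u_N(X)$ has oscillation at least $\varepsilon$. Then $J_N/N\to0$ in probability.*

**Proof of Lemma 4.1.** Suppose that, along a subsequence, the increment exceeds some $\delta>0$ with probability at least $2p>0$. Let $\mu_N$ be the measure associated with $(a_N,b_N)$, and let $u_N$ be its potential. For $\lambda>0$,
$$\mathcal E_1(u_N\wedge\lambda,u_N\wedge\lambda)\le\mathcal E_1(u_N,u_N\wedge\lambda)\le\lambda\,\mu_N(\overline D).$$
Applying (3.2) to $u_N\wedge\lambda$, we can fix $\lambda$ so large that
$$P\Big(\sup_{t\le T}u_N(X_t)>\lambda\Big)\le p\quad\text{for all }N. \tag{4.1}$$
Let $\tilde\mu_N$ be the restriction of $\mu_N$ to $\{u_N\le\lambda\}$, and let $\tilde u_N$ be its potential. Then
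$$\mathcal E_1(\tilde u_N,\tilde u_N)=\int\tilde u_N\,d\tilde\mu_N\le\int\tilde u_N\,d\mu_N=\int u_N\,d\tilde\mu_N\le\lambda\,\mu_N(\overline D).$$
Along a further subsequence, $\tilde u_N$ therefore converges weakly in $H^1(D)$ to some $u$.

By (F3), the process $S[\tilde u_N]$ is nondecreasing, and it agrees with $A[a_N,b_N]$ on $[0,T]$ outside the event in (4.1). Hence, for each $h\in(0,1)$,
$$\liminf_N E\big(S_{\tau+h}[\tilde u_N]-S_\tau[\tilde u_N]\big)\ge\delta p .$$
By (3.2), the expectation is a bounded linear functional of $\tilde u_N$. Consequently $E(S_{\tau+h}[u]-S_\tau[u])\ge\delta p$ for all such $h$. But $S[u]$ is continuous, so (3.2) and dominated convergence show that this expectation tends to zero with $h$. This is a contradiction. ∎

**Proof of Lemma 4.2.** Put $M=M^{u_N}$ and $\delta=\varepsilon/3$. Starting at time zero, mark the successive times at which $M$ has moved by $\delta$ since the preceding mark. Let $\nu_t$ be the number of marks in $(0,t]$, and let $\bar M_t$ be the displacement since the last mark. Then $|\bar M|\le\delta$, and Itô's formula gives
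$$\delta^2\nu_t+\bar M_t^2-\int_0^t|\nabla u_N(X_s)|^2ds=2\int_0^t\bar M_s\,dM_s .$$
By Doob's inequality, the supremum over $[0,T]$ of the square of the right side has $P_D$-integral at most $CN$. By time reversal, the same holds for $\widehat M^{u_N}$.

If $u_N(X)$ oscillates by at least $\varepsilon$ on an interval, then by (3.1) so does $M$ on that interval, or $\widehat M^{u_N}$ on the reversed interval. The corresponding count of marks then increases by at least one. Therefore
$$\delta^2J_N\le2\int_\tau^{t_N}|\nabla u_N(X_s)|^2ds+\xi_N,\qquad E\xi_N^2\le CN .$$
Now divide by $N$ and apply Lemma 4.1 with $a_N=|\nabla u_N|^2/N$ and $b_N=0$. ∎

## 5. Construction of approximately harmonic coordinates

This section is deterministic. Let $f$ be a compactly supported Lipschitz function satisfying (1.2), and let $g$ be a bounded Borel version of $\nabla f$. Put $\Omega=\{x_d>f(x')\}$ and $\partial_\gamma=\partial_d-g(x')\cdot\nabla'$.

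For $j\ge0$ let $f_j$ be the convolution of $f$ with $2^{jm}\phi(2^j\cdot)$. Here $\hat\phi$ is real, even and smooth, equals one for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. Put $g_j=\nabla f_j$ and, for $j\ge1$, $h_j=g_j-g_{j-1}$. The spectrum of $h_j$ lies in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$. The Lipschitz bound and (1.2) give
$$|g_j|+2^j|f-f_j|\le C_0,\qquad \|h_j\|_2+\|g-g_j\|_2+2^j\|f-f_j\|_2\le C_02^{-j/2}. \tag{5.1}$$
Define weights on $\mathbb R^d$ by $w_0=1$ and
$$w_j=\mathcal T_j\Big(\sum_{i\ge j}2^{j-i}|h_i|\Big)\ \ (j\ge1),\qquad s_j=\sum_{i=0}^j2^{i-j}w_i,\qquad \bar w_j=\sum_{i=1}^jw_i .$$
Thus $w_j\le s_j\le C_0$. Given $N\ge1$, put
$$w=\bar w_{2N},\qquad v=\sum_{j=0}^{2N}2^jw_j .$$
On $\partial\Omega$ put
$$b=\sum_{0\le i\le j\le2N}2^iw_iw_j+N2^Nr,\qquad r(\hat y)=|g-g_{2N}|(y)+4^N|f-f_{2N}|(y).$$

**Lemma 5.1.** *We have $w+|\nabla w|\le C_0v$. For each ball $U$,*
$$\int_Uv^2\,dx+\int_{U\cap\partial\Omega}b\,d\sigma\le C_UN .$$

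**Theorem 5.2.** *Let $\varepsilon>0$ be sufficiently small, depending only on $d$ and $f$. For all $1\le k\le N$ and $c\in\mathbb R$ there are smooth maps $\Phi,\alpha:\mathbb R^d\to\mathbb R^m$, with $|\alpha|\le C_0$, which have the following properties. Suppose that $x,z\in\overline\Omega$ satisfy*
$$|x-z|\le2^{-k},\qquad |w(x)\wedge w(z)-c|\le2\varepsilon. \tag{5.2}$$
*Then*
$$|\Phi(x)-\Phi(z)-(x'-z')|\le C_0\varepsilon2^{-k}, \tag{5.3}$$
$$2^k|\nabla\Phi(x)-\nabla\Phi(z)|+|\nabla\alpha(x)|\le C\big(v(x)+v(z)\big), \tag{5.4}$$
$$2^k|\Delta\Phi(x)-\Delta\Phi(z)|+|\Delta\alpha(x)|\le C\big(v(x)^2+v(z)^2\big). \tag{5.5}$$
*If, moreover, $x_*\in\{x,z\}$ lies on $\partial\Omega$, then*
$$2^k|\partial_\gamma\Phi(x_*)+\alpha(x)|+|\nabla\alpha(x)|\le Cb(x_*), \tag{5.6}$$
*and*
$$|f(x')-f(z')-\alpha(x)\cdot(x'-z')|\le C_0\varepsilon2^{-k}\quad\text{or}\quad b(x_*)\ge2^k/C. \tag{5.7}$$

The proof uses one corrector for each frequency. We write $F=O_j(\rho)$ if $|\nabla^aF|\le C2^{aj}\rho$ for every $a\ge0$, with $C$ depending on $a$. For a function of $y\in\mathbb R^m$, the weight $\rho$ is evaluated at $\hat y$. By (3.3), each of $w_j$ and $s_j$ takes comparable values at points within distance $C_02^{-j}$ of each other. We use this repeatedly.

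Fix $\kappa\ge2$ such that $|f-f_j|<\kappa2^{-j}$ for all $j$, and put
$$\Omega_j=\{x:\operatorname{dist}(x,\Omega)<\kappa2^{-j}\},\qquad \partial_{\gamma_j}=\partial_d-g_j(x')\cdot\nabla' .$$

**Lemma 5.3.** *For each $j\ge1$ there is a smooth map $u_j:\mathbb R^d\to\mathbb R^m$ such that*
$$u_j=O_j(2^{-j}w_j),\qquad \Delta u_j=O_j(2^jw_js_j)\qquad\text{on }\Omega_j,$$
*and*
$$(\partial_{\gamma_j}u_j)(y,f_j(y))=h_j(y)+O_j(w_js_j).$$
*The constants are of type $C_0$.*

**Proof of Lemma 5.1.** The first assertion follows from (3.3). By (3.4), (5.1) and the Cauchy–Schwarz inequality, for $0\le i\le j$,
$$\int_Uw_iw_j\,dx\le C_U2^{-(i+j)/2-j},\qquad \int_{U\cap\partial\Omega}w_iw_j\,d\sigma\le C_U2^{-(i+j)/2}.$$
So the pair $(i,j)$ contributes at most $C_U2^{(i-j)/2}$ to each of the two integrals in the lemma. These contributions sum to at most $C_UN$. Finally, $\|r\|_2\le C_02^{-N}$ by (5.1). ∎

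**Proof of Lemma 5.3.** Because of its spectrum, $h_j$ is its own convolution with a Schwartz kernel at scale $2^{-j}$. The function $2^j(f_j-f_{j-1})$ is also a convolution of $h_j$ with such a kernel. Hence
$$h_j=O_j(w_j),\qquad f_j-f_{j-1}=O_j(2^{-j}w_j),\qquad \nabla g_j=O_j(2^js_j). \tag{5.8}$$
For $p\in\mathbb R^m$ and $\xi\ne0$ let
$$q=\sqrt{(1+|p|^2)|\xi|^2-(p\cdot\xi)^2}\ge|\xi|,\qquad \lambda=\frac{q-ip\cdot\xi}{1+|p|^2},$$
and define the $\mathbb R^m$-valued function
$$H(y,t,p)=-(2\pi)^{-m}\int e^{i\xi\cdot y-\lambda t}\,q^{-1}\,\hat h_j(\xi)\,d\xi .$$
Substitution shows that
$$\big((\nabla_y-p\,\partial_t)^2+\partial_t^2\big)H=0,\qquad \big((1+|p|^2)\partial_t-p\cdot\nabla_y\big)H\big|_{t=0}=h_j. \tag{5.9}$$
Insert in the integral a smooth annular cutoff equal to one on the spectrum of $h_j$. Integration by parts in the resulting convolution kernel gives, for $|p|\le C_0$ and $t\ge-C_02^{-j}$,
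$$|\nabla_{y,t}^a\nabla_p^lH|\le C_02^{(a-1)j}e^{-2^jt/C_0}\,w_j(\hat y). \tag{5.10}$$

Set $u_j(x)=H(x',x_d-f_j(x'),g_j(x'))$. For $i\le j$, $y=x'$ and $t=x_d-f_j(x')$, (3.3) gives $w_i(\hat y)\le C_0\langle2^jt\rangle^{m+2}w_i(x)$. The exponential in (5.10) absorbs these polynomial factors, and the bound on $u_j$ follows.

By (5.9), every term which remains in $\Delta u_j$, or in $(\partial_{\gamma_j}u_j)(y,f_j(y))-h_j(y)$, contains a derivative of $g_j$. By (5.8) it therefore carries an additional factor $s_j$. This proves the other two assertions. ∎

**Proof of Theorem 5.2.** We begin with three inequalities. For $j\ge k\ge1$ the definition of the weights gives $w_j\le\min(C_0,2^{(m+1)(j-k)}w_k)$. Hence
$$\sum_{j>k}2^{k-j}w_j\le C_0w_k^{1/(m+2)}. \tag{5.11}$$
Summing (5.8), we obtain on $\partial\Omega$
$$2^k|f-f_k|\le C_0w_k^{1/(m+2)}, \tag{5.12}$$
$$|g-g_j|+2^j|f-f_j|\le C_0(w-\bar w_j)+r,\qquad j\le2N. \tag{5.13}$$

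*Step 1: the choice of frequencies.* Fix a smooth $\psi:\mathbb R\to[0,1]$ which equals one on $[-1,1]$ and vanishes outside $[-2,2]$. For $1\le j\le k$ put
$$\theta_j=\psi\Big(\frac{\bar w_j-c}{3\varepsilon}\Big)\,\psi\Big(\frac{s_j}{\varepsilon^2}\Big),\qquad \rho_j=w_j(s_j+1-\theta_j).$$
Both $\nabla\bar w_j$ and $\nabla s_j$ are $O_j(2^js_j)$, so $\nabla\theta_j=O_j(2^js_j)$. It follows that $\rho_j$ also takes comparable values at points within distance $C_02^{-j}$.

On the support of $\theta_j$ we have $s_j\le2\varepsilon^2$ and $|\bar w_j-c|\le6\varepsilon$. Thus $|\nabla\theta_j|\le C_02^j$, with a constant independent of $\varepsilon$. Considering the first and last indices in the sum, we also obtain, at every point,
$$\sum_{j\le k}w_j\,1_{\operatorname{supp}\theta_j}\le2\varepsilon^2+12\varepsilon\le14\varepsilon. \tag{5.14}$$

We claim that (5.2) implies
$$\rho_j\le Cw_j\,(s_j+w-\bar w_j)\quad\text{at both }x\text{ and }z. \tag{5.15}$$
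By symmetry it suffices to consider $x$, and we may assume $\theta_j(x)<1$. There are three possibilities.

* $s_j(x)>\varepsilon^2$.
* $\bar w_j(x)<c-3\varepsilon$. Then $w(x)-\bar w_j(x)>\varepsilon$ by (5.2).
* $\bar w_j(x)>c+3\varepsilon$. Then the minimum in (5.2) is attained at $z$, so $\bar w_j(z)\le c+2\varepsilon$. Hence $\varepsilon\le|\bar w_j(x)-\bar w_j(z)|\le C_0s_j(x)$.

In each case $s_j+w-\bar w_j\ge1/C$ at $x$, which proves (5.15).

*Step 2: the frequencies up to $k$.* Start with $\Phi_0(x)=x'$. Given $\Phi_{j-1}$, let $P_{j-1}=\nabla'\Phi_{j-1}$, an $m\times m$ matrix. Let $\tilde P_j$ be its convolution with a standard mollifier supported in $B_{2^{-j}}(0)\subset\mathbb R^d$. Define
$$\chi_j=\theta_j\tilde P_ju_j,\qquad \Phi_j=\Phi_{j-1}+\chi_j .$$
Suppose that $|\nabla\Phi_{j-1}-\nabla\Phi_0|\le1$ on $\Omega_{j-1}$. Since $\Omega_j+B_{2^{-j}}(0)\subset\Omega_{j-1}$, we then have $|\nabla^a\tilde P_j|\le C_02^{aj}$ on $\Omega_j$. Consequently, on $\Omega_j$,
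$$\chi_j=O_j(2^{-j}w_j),\qquad |\nabla\chi_j|\le C_0w_j1_{\operatorname{supp}\theta_j}.$$
For small $\varepsilon$, induction and (5.14) now give, for every $j\le k$,
$$|\nabla\Phi_j-\nabla\Phi_0|\le C_0\varepsilon\le1,\qquad \nabla^2\Phi_j=O_j(2^js_j)\qquad\text{on }\Omega_j. \tag{5.16}$$
It follows that $\nabla\tilde P_j=O_j(2^js_j)$ and $\tilde P_j-P_{j-1}=O_j(s_j)$ on $\Omega_j$. With Lemma 5.3 and the product rule this yields
$$\Delta\chi_j=O_j(2^jw_js_j)\quad\text{on }\Omega_j, \tag{5.17}$$
$$\partial_{\gamma_j}\chi_j=\theta_jP_{j-1}h_j+O_j(w_js_j)\quad\text{on the graph of }f_j. \tag{5.18}$$

*Step 3: the map $\alpha$.* Put $\alpha_j(y)=-(\partial_{\gamma_j}\Phi_j)(y,f_j(y))$. Then $\alpha_0=g_0$, and $|\alpha_j-g_j|\le C_0\varepsilon$ by (5.16). With $F=-\partial_{\gamma_{j-1}}\Phi_{j-1}$ we have
$$(\alpha_j-\alpha_{j-1})(y)=\big(P_{j-1}h_j-\partial_{\gamma_j}\chi_j\big)(y,f_j(y))+F(y,f_j(y))-F(y,f_{j-1}(y)).$$
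The first term is $O_j(\rho_j)$ by (5.18). We have $\partial_dF=O_j(2^js_j)$ on $\Omega_{j-1}$, so the difference of the last two terms is $O_j(w_js_j)$ by (5.8). Hence $\alpha_j-\alpha_{j-1}=O_j(\rho_j)$.

Let $\psi_j(x)=\psi\big(2^j(x_d-f_j(x'))/\kappa_1\big)$. We fix $\kappa_1\ge2\kappa$, depending only on $d$ and $f$, so that $\psi_j=1$ within distance $2^{-j}$ of $\partial\Omega$. Define
$$\alpha(x)=g_0(x')+\sum_{j=1}^k\psi_j(x)\,(\alpha_j-\alpha_{j-1})(x').$$
For fixed $x$, the sequence $\psi_j(x)$ passes from one to zero over at most $C_0$ indices. Telescoping therefore gives $|\alpha|\le C_0$. Within distance $2^{-k}$ of $\partial\Omega$ we have $\alpha(x)=\alpha_k(x')$. The $j$th summand is $O_j(\rho_j)$ on $\mathbb R^d$, and so
$$|\nabla\alpha|\le C\Big(1+\sum_{j\le k}2^j\rho_j\Big),\qquad |\Delta\alpha|\le C\Big(1+\sum_{j\le k}4^j\rho_j\Big).$$
Since $\rho_j\le C_0w_j$, the first bound gives $|\nabla\alpha|\le Cv$. By (5.15), the second gives $|\Delta\alpha(x)|\le Cv(x)^2$. If $x_*\in\{x,z\}\cap\partial\Omega$, then (5.15) and the comparability of the values of $\rho_j$ give $|\nabla\alpha|\le Cb(x_*)$ on the segment from $x$ to $z$. In particular,
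$$2^k|\alpha(x)-\alpha_k(x_*')|+|\nabla\alpha(x)|\le Cb(x_*). \tag{5.19}$$

*Step 4: the higher frequencies.* With $P_k=\nabla'\Phi_k$, define
$$\Phi=\Phi_k+Qu,\qquad Q=\psi\big(s_k/\varepsilon^{m+2}\big)P_k,\qquad u=\sum_{j=k+1}^{2N}u_j .$$
On $\overline\Omega$ we have $|Q|\le C_0$ and $\nabla Q=O_k(2^ks_k)$. By Lemma 5.3 and (5.11), $|Qu|\le C_0\varepsilon2^{-k}$ there. The segment from $x$ to $z$ lies in $\Omega_k$, so (5.16) gives (5.3).

Along the same segment, (5.16) and (5.17) give
$$|\nabla^2\Phi_k|\le Cv(x),\qquad |\nabla\Delta\Phi_k|\le C\sum_{j\le k}4^jw_j(x)s_j(x)\le Cv(x)^2 .$$
Since $2^ks_k\le2^js_j\le v$ for $k\le j\le2N$, Lemma 5.3 gives on $\overline\Omega$
$$|\nabla(Qu)|\le C\sum_{j=k+1}^{2N}w_j\le C2^{-k}v,\qquad |\Delta(Qu)|\le C\sum_{j=k+1}^{2N}2^js_jw_j\le C2^{-k}v^2 .$$
Together with Step 3, these estimates prove (5.4) and (5.5).

*Step 5: the boundary estimates.* At a point $x_*\in\partial\Omega$,
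$$\partial_\gamma\Phi+\alpha_k=(\partial_{\gamma_k}\Phi_k+\alpha_k)+(Q-P_k)(g-g_k)+(\partial_\gamma Q)u+Q\big(\partial_\gamma u-(g-g_k)\big).$$
The first three terms are bounded, respectively, by $C2^ks_k|f-f_k|$, $Cs_k|g-g_k|$ and $Cs_k(w-\bar w_k)$. By (5.13), each is at most
$$Cs_k(w-\bar w_k+r)\le C2^{-k}b .$$
For the last term, we move from the graph of $f_j$ to that of $f$ in Lemma 5.3 and replace $g_j$ by $g$. This gives
$$|\partial_\gamma u_j-h_j|\le C_0w_j\big(s_j+2^j|f-f_j|+|g-g_j|\big).$$
Summing and using (5.13), we obtain
$$|\partial_\gamma u-(g-g_k)|\le r+C_0\sum_{j=k+1}^{2N}w_j(s_j+w-\bar w_j+r)\le C2^{-k}b .$$
With (5.19), this proves (5.6).

Finally, $2^ks_k^2\le2b$ on $\partial\Omega$. So the second alternative in (5.7) holds if $s_k(x_*)>\varepsilon^{m+2}$. Otherwise (5.12) gives $|f-f_k|\le C_0\varepsilon2^{-k}$ at $x'$ and $z'$, and (5.8) shows that $g_k$ varies by at most $C_0\varepsilon$ on the segment between them. Since $|\alpha(x)-g_k(x')|=|\alpha_k(x')-g_k(x')|\le C_0\varepsilon$, the first alternative holds. ∎

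## 6. Proof of Theorems 1.2, 1.3 and 1.7

The first two proofs use the same localization. Let $X,Y$ be solutions from $x\in D$, with the same Wiener process and filtration, and suppose that they differ with positive probability.

On the event $\{\sup_{t\le t_0}|W_t|<\operatorname{dist}(x,\partial D)\}$, both processes equal $x+W$ up to time $t_0$. The probability of this event tends to one as $t_0\downarrow0$. We choose $t_0$ small, condition on the event, and shift time by $t_0$. The solutions still differ with positive probability, and now $X_0=Y_0$ has a bounded density. A solution which was a reflecting Brownian motion remains one, by the Markov property. Section 4 therefore applies to it.

Put
$$Z=X-Y=(Z',Z^d),\qquad \tau=\inf\{t:Z_t\ne0\},\qquad \tau_k=\inf\{t:|Z_t|=2^{-k}\}.$$
Then $\tau_k\downarrow\tau$. Also $X_\tau\in\partial D$ on $\{\tau<\infty\}$, because $Z$ is constant while both processes are in $D$. By countability, there are $T>0$, a chart $U$ satisfying the assumed condition, and a ball $V$ with $\overline V\subset U$, such that
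$$\mathsf E=\{\tau<T,\ X_\tau\in V\}\quad\text{has positive probability.} \tag{6.1}$$
Fix $\varphi\in C_c^\infty(U)$ equal to one on $V$, and let
$$\zeta=T\wedge\inf\{t\ge\tau:X_t\notin V\text{ or }Y_t\notin V\}.$$
Then $\mathsf E=\{\tau<\zeta\}$. On $[\tau,\zeta]$ let $\ell^X$ and $\ell^Y$ be the vertical components of the two reflection terms. They are nondecreasing, and
$$dZ^d=d\ell^X-d\ell^Y. \tag{6.2}$$
If $X$ is a reflecting Brownian motion, then $dX=dW+(-g(X'),1)\,d\ell^X$ and $d\ell^X\le dL^X$, where $g=\nabla f$. When we apply Section 4, all random times are truncated at $T$.

**Proof of Theorem 1.2.** We first assume that both $X$ and $Y$ are reflecting Brownian motions, and contradict (6.1). Let $\varepsilon$ be as in Theorem 5.2; it will be fixed below. Choose an integer $\Lambda\ge1$ with $2^{-\Lambda}\le\varepsilon$, and let $\eta\in(0,1)$. For each $N$, let $w,v,b$ be as in Section 5. Let $A$ be the sum of the functionals $A[v^21_V,b1_V]$ of $X$ and of $Y$.

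For $1\le k\le N$ put $I_k=[\tau_{k+\Lambda},\tau_k]$. Let $\mathsf Q_k$ be the event that all of the following hold:

* $\tau_k<\zeta$;
* $A$ increases by less than $\eta$ on $I_k$;
* both $w(X)$ and $w(Y)$ have oscillation less than $\varepsilon$ on $I_k$.

*Step 1: on $\mathsf E$, most of these events occur.* Let $\mathcal K_N$ be the set of multiples of $\Lambda$ in $[N/2,N]$, and put $t_N=\tau_{\lceil N/2\rceil}$. On $\{t_N<\zeta\}$ the intervals $I_k$, $k\in\mathcal K_N$, are nonoverlapping subintervals of $[\tau,t_N]$. The number of $k\in\mathcal K_N$ for which $\mathsf Q_k$ fails is then at most
$$\eta^{-1}(A_{t_N}-A_\tau)+J_N^X+J_N^Y,$$
where $J_N^X,J_N^Y$ are the counts in Lemma 4.2 for $u_N=\varphi w$.

By Lemma 5.1, Lemma 4.2 applies to $\varphi w$, and Lemma 4.1 applies to $(v^21_V/N,\,b1_V/N)$. So the displayed quantity, divided by $N$, tends to zero in probability on $\mathsf E$. Since $\mathsf Q_k\subset\mathsf E$ and $\{t_N<\zeta\}\uparrow\mathsf E$, we obtain
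$$\frac1{|\mathcal K_N|}\sum_{k\in\mathcal K_N}P(\mathsf Q_k)\longrightarrow P(\mathsf E). \tag{6.3}$$

*Step 2: each of these events is unlikely.* Write $\varrho=\tau_{k+\Lambda}$ and work on $\{\varrho<\zeta\}$. Let $c$ be a multiple of $\varepsilon$ nearest to $w(X_\varrho)\wedge w(Y_\varrho)$, and take $\Phi,\alpha$ from Theorem 5.2. The variable $c$ is known at time $\varrho$ and takes countably many values, so Itô's formula applies to these maps after $\varrho$. Define
$$\vartheta=\tau_k\wedge\zeta\wedge\inf\big\{t\ge\varrho:A_t-A_\varrho\ge\eta\ \text{ or }\ |w(X_t)\wedge w(Y_t)-c|\ge2\varepsilon\big\}.$$
The pair $(X_t,Y_t)$ satisfies (5.2) on $[\varrho,\vartheta]$, and $\vartheta=\tau_k$ on $\mathsf Q_k$. Put
$$R=\Phi(X)-\Phi(Y)+\alpha(X)Z^d .$$
By Itô's formula and (6.2),
$$\begin{aligned}dR={}&\big(\nabla\Phi(X)-\nabla\Phi(Y)+Z^d\nabla\alpha(X)\big)\,dW+\tfrac12\big(\Delta\Phi(X)-\Delta\Phi(Y)+Z^d\Delta\alpha(X)\big)\,dt\\&+\big(\partial_\gamma\Phi(X)+\alpha(X)+Z^d\partial_\gamma\alpha(X)\big)\,d\ell^X-\big(\partial_\gamma\Phi(Y)+\alpha(X)\big)\,d\ell^Y .\end{aligned}$$
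By (5.4)–(5.6), on $[\varrho,\vartheta]$ the martingale part has quadratic variation at most $C4^{-k}\eta$. The remaining part has total variation at most $C2^{-k}\eta$. Writing $R^*=\sup_{[\varrho,\vartheta]}|R-R_\varrho|$, we conclude that
$$E\big[(2^kR^*)^2;\ \varrho<\zeta\big]\le C\eta. \tag{6.4}$$

It remains to recover $Z$ from $R$. By (5.3),
$$|R-Z'-\alpha(X)Z^d|\le C_0\varepsilon2^{-k}. \tag{6.5}$$
Since $|Z_\varrho|\le\varepsilon2^{-k}$, this gives $|R|\le R^*+C_0\varepsilon2^{-k}$ on $[\varrho,\vartheta]$. Suppose that $X_t\in\partial D$ and that the first alternative in (5.7) holds. Then, with $\alpha=\alpha(X_t)$,
$$Z^d_t\le f(X_t')-f(Y_t')\le\alpha\cdot Z_t'+C_0\varepsilon2^{-k}\le\alpha\cdot R_t-|\alpha|^2Z_t^d+C_0\varepsilon2^{-k}.$$
Hence $Z_t^d\le R^*+C_0\varepsilon2^{-k}$.

By (6.2), $Z^d$ can therefore increase above this level only at times when $X_t\in\partial D$ and $b(X_t)\ge2^k/C$. The total $\ell^X$-measure of those times in $[\varrho,\vartheta]$ is at most $C\eta2^{-k}$. The same argument, with $Y_t\in\partial D$, applies to $-Z^d$. Using (6.5) to bound $Z'$, we arrive at
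$$2^k\sup_{[\varrho,\vartheta]}|Z|\le C_1(\varepsilon+2^kR^*)+C\eta, \tag{6.6}$$
where $C_1$ depends only on $d$ and $f$.

Now fix $\varepsilon\le1/(4C_1)$, and take $\eta$ so small that the last term in (6.6) is at most $1/4$. On $\mathsf Q_k$ the left side of (6.6) equals one, so $2^kR^*\ge1/(2C_1)$. By (6.4), $P(\mathsf Q_k)\le C\eta$, uniformly in $k$ and $N$. Then (6.3) gives $P(\mathsf E)\le C\eta$ for all small $\eta$, which contradicts (6.1).

*Step 3: strong existence.* We use the argument of Yamada and Watanabe [12, Section IV.1]. Take two copies $(X,W)$ and $(Y,W)$ of the pair in (F1), started at $x$ and conditionally independent given $W$. Then $W$ is a Wiener process in their joint filtration, and Steps 1 and 2 show that $X=Y$. The conditional law of $X$ given $W$ is thus a point mass, so $X=\Psi(W)$ for an adapted measurable map $\Psi$. For any Wiener process $W$, the process $\Psi(W)$ is a reflecting Brownian motion driven by $W$. Any other one has the same joint law with $W$, and hence equals $\Psi(W)$ a.s. ∎

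**Proof of Theorem 1.3.** Let $Y$ be any solution. Since (V) implies (N), Theorem 1.2 provides a strong reflecting Brownian motion $X$ driven by the same Wiener process. Suppose that $X\ne Y$ with positive probability, and localize as above. We shall use Section 4 for $X$ only.

For $k\ge2$ let
$$\omega_k=\mathcal T_k\beta_k,\qquad \beta_k(y)=\operatorname{diam}G\big(B_{3\cdot2^{-k}}(y)\big).$$
The functions $\beta_k$ are lower semicontinuous and uniformly bounded. By (1.3) and (3.4),
$$\int_{\mathbb R^d}4^k\omega_k\,dx+\int_{\partial D\cap U}2^k\omega_k\,d\sigma\le C. \tag{6.7}$$
Let $A^k=A[4^k\omega_k1_V,2^k\omega_k1_V]$ be the corresponding functional of $X$, and put $\zeta_k=\tau_k\wedge\zeta$. Below, all limits of random variables are in probability on $\mathsf E$. By Lemma 4.1,
$$A^k_{\zeta_k}-A^k_\tau\to0. \tag{6.8}$$
By Itô's formula and (3.3), both the quadratic variation of $\omega_k(X)$ and the total variation of its finite variation part on $[\tau,\zeta_k]$ are at most $C(A^k_{\zeta_k}-A^k_\tau)$. Hence, for any predictable processes $H^k$ with $|H^k|\le1$ on $[\tau,\zeta_k]$,
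$$\int_\tau^{\zeta_k}H^k\,d\omega_k(X)\to0. \tag{6.9}$$

By (3.3) and (6.7), the functions $\varphi\omega_k$ are bounded in $H^1(D)$ and tend to zero in $L^2(D)$. So they tend weakly to zero in $H^1(D)$. The linear functional $u\mapsto E[u(X_\tau);\mathsf E]$ is bounded by (3.2), and $\omega_k\ge0$. Therefore $\omega_k(X_\tau)\to0$, and (6.9) with $H^k=1$ gives
$$\omega_k(X_{\zeta_k})\to0. \tag{6.10}$$

Let $t\in[\tau,\zeta_k]$, and suppose that $Y_t\in\partial D$ and $p\in G(Y_t')$. Then
$$(Y_t-X_t)\cdot(-p,1)\le f(Y_t')-f(X_t')-p\cdot(Y_t'-X_t')\le2^{-k}\operatorname{diam}G\big(B_{2^{1-k}}(X_t')\big).$$
This diameter is at most $\beta_k(y)$ whenever $|y-X_t'|\le2^{-k}$. Since $X_t$ is within $2^{-k}$ of the graph of $f$, the right side is at most $C2^{-k}\omega_k(X_t)$. If $X_t\in\partial D$, the same bound holds for $(X_t-Y_t)\cdot(-p,1)$ with $p\in G(X_t')$. Using (6.2), we find
$$d|Z|^2\le C2^{-k}\omega_k(X)\,(d\ell^X+d\ell^Y)=C2^{-k}\omega_k(X)\,(2\,d\ell^X-dZ^d).$$
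Since $Z_\tau=0$ and $2^k|Z^d|\le1$ on $[\tau,\zeta_k]$, integration by parts gives
$$4^k|Z_{\zeta_k}|^2\le C\Big(2(A^k_{\zeta_k}-A^k_\tau)+\omega_k(X_{\zeta_k})+\int_\tau^{\zeta_k}2^kZ^d\,d\omega_k(X)\Big).$$
The right side tends to zero by (6.8)–(6.10). On $\mathsf E$, however, the left side equals one for all large $k$. This contradicts (6.1). ∎

**Proof of Theorem 1.7.** By Theorem 1.3 it suffices to show that $D$ is a Lipschitz domain and that (V) holds. Let $z\in\partial D$. Near $z$ only the sets $K_i$ containing $z$ matter, and $z$ lies on the boundary of each of them. Let $o$ be a common interior point of these sets, and choose $e_d=(z-o)/|z-o|$.

Near $z$, each of these sets has the form $\{x_d\le f_i(x')\}$ with $f_i$ concave and Lipschitz. Thus $D$ is locally the region above
$$f=\max_if_i=\max_i\Big(-\sum_{l\ne i}f_l\Big)+\sum_lf_l,$$
which is a difference of convex functions.

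Let $\partial$ denote Clarke's generalized gradient [9]. Let $G(y)$ be the convex hull of the sets $\partial f_i(y)$ for which $f_i(y)=f(y)$. Then $\Gamma(\hat y)$ is generated by the vectors $(-p,1)$ with $p\in G(y)$. Also $\nabla f(y)\in G(y)$ wherever $f$ and all the $f_i$ are differentiable.

If $f_i(y)=f(y)$, then $f-f_i$ has a minimum at $y$, so $\partial f(y)$ meets $\partial f_i(y)$. For every small ball $B$ near $z'$ this gives
$$\operatorname{diam}G(B)\le\operatorname{diam}\partial f(B)+2\sum_i\operatorname{diam}\partial f_i(B).$$
Condition (V) now follows from Lemma A.1 and Remark A.2. ∎

## Appendix: Geometry of convex graphs

**Lemma A.1.** *Let $f$ be a difference of finite convex functions near $y_0\in\mathbb R^m$. There is a neighborhood $O$ of $y_0$ such that, for all small $r>0$,*
$$\int_O\operatorname{diam}\partial f(B_r(y))\,dy\le Cr .$$

**Proof.** Since $\partial(f_1-f_2)\subset\partial f_1-\partial f_2$, we may assume that $f$ is convex. Let $\mathcal Mf(y)$ be the mean of $f$ over $B_{3r}(y)$. Choose $p\in\partial f(y)$ and put $F(z)=f(z)-f(y)-p\cdot(z-y)$. This function is convex and nonnegative. For $\tilde p\in\partial f(B_r(y))$, the subgradient inequality and the sub-mean-value property give
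$$r|\tilde p-p|\le\sup_{B_{2r}(y)}F\le3^m\mathcal MF(y)=3^m\big(\mathcal Mf(y)-f(y)\big).$$
Let $\varphi\ge0$ be a smooth cutoff which equals one on $O$ and has compact support in the interior of the domain of $f$. Since $\mathcal Mf\ge f$ and $\mathcal M$ is symmetric,
$$\int_O(\mathcal Mf-f)\le\int\varphi\,(\mathcal Mf-f)=\int f\,(\mathcal M\varphi-\varphi)\le Cr^2 .$$
Dividing by $r$ proves the lemma. ∎

**Remark A.2.** It suffices to verify (1.3) for small $r$, with the integral restricted to a neighborhood $O$ of the point under consideration. To see this, take $\varphi\in C_c^\infty(O)$ equal to one near that point. Replace $f$ by $\varphi f$ and $G(y)$ by $\varphi(y)G(y)+f(y)\nabla\varphi(y)$, extend them by zero, and shrink $U$. Within distance $r$ of the support of $\varphi$, the new integrand is at most $C(\operatorname{diam}G(B_r(y))+r)$, and elsewhere it vanishes. The same cutoff shows that (1.2) is a local condition.
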